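# Zero Lyapunov exponents and failure of Hölder continuity for generic multi-frequency and skew-shift Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schrödinger operators on $\mathbb Z$ generated by a Diophantine translation of $\mathbb T^d$, $d\ge2$, or by a Diophantine skew-shift. We prove that the Bochi–Mañé dichotomy holds for them in every $C^r$ topology, including $C^\infty$. For a generic smooth potential, however large, the Lyapunov exponent vanishes on a dense subset of the spectrum. For a generic analytic or Gevrey potential, the Lyapunov exponent and the integrated density of states are not Hölder near any spectral energy with positive exponent. In contrast, after an arbitrarily small Gaussian analytic perturbation of any $C^1$ potential, the exponent is almost surely positive at all energies for large coupling, and Hölder continuity and Anderson localization hold wherever it is positive.

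## 1. Introduction

Throughout, $T$ is one of the maps
$$Tx=x+\omega\ \text{ on }\mathbb T^d\ (d\ge2),\qquad T(x_1,x_2)=(x_1+x_2,\,x_2+\omega)\ \text{ on }\mathbb T^2 .$$
The frequency is fixed and Diophantine: for some $c>0$ and $\tau\ge1$, we have $\operatorname{dist}(k\cdot\omega,\mathbb Z)\ge c|k|^{-\tau}$ for all integer $k\neq0$. For a real continuous function $v$, let
$$(H_v(x)\psi)_n=\psi_{n+1}+\psi_{n-1}+v(T^nx)\psi_n .$$
We write $\Sigma_v$ for the spectrum, $L_v(E)$ for the Lyapunov exponent and $\nu_v$ for the density of states measure. The distribution function of $\nu_v$ is the integrated density of states (IDS).

### Previous results

*Positivity.* For nonconstant analytic $v$ and large $\lambda$, the exponent $L_{\lambda v}$ is positive at all energies. This is due to Sorets–Spencer [SS] for one frequency, Bourgain–Goldstein [BG] for several, and Bourgain–Goldstein–Schlag [BGS] for the skew-shift. Klein [K] extended the last two results to Gevrey functions without flat points, and explained why his method stops at that class.

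Results for less regular potentials exclude some energies or vary the potential [Bj, Ch, CGS, Chu]. An exception is the theorem of Wang–Zhang [WZ] on cosine-like $C^2$ potentials with one frequency.

In the other direction, Bochi [Bo] proved that a $C^0$-generic cocycle is uniformly hyperbolic or has zero exponent. In high regularity, specially constructed one-frequency examples show that the exponent can be discontinuous, and that its positivity is not an open condition [WY1, WY2, GWYZ, XZ].

*Regularity.* For analytic potentials and one frequency, Goldstein–Schlag [GS] proved Hölder continuity of $L_v$ and the IDS where $L_v>0$. Ye–You [YY] recently gave examples with exact Hölder exponent $1/(2k)$, for each $k$. For several frequencies and for the skew-shift, the known modulus is $\exp(-c|\log t|^\eta)$ with $\eta<1$ [GS, BGS, K]. To my knowledge, whether Hölder continuity holds in these cases has been open since [GS].

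### Results

"Generic" means belonging to a dense $G_\delta$ set.

**Theorem 1.** Let $r\in\{1,2,\dots,\infty\}$.

(a) If $v\in C^r(\mathbb T^d)$ and $E\in\Sigma_v$, then $v$ is a $C^r$ limit of potentials $u$ with $L_u(E)=0$. For each $E$, a generic $v\in C^r$ satisfies $E\notin\Sigma_v$ or $L_v(E)=0$.

(b) For generic $v\in C^r$, the set $\{E\in\Sigma_v:L_v(E)=0\}$ is a dense $G_\delta$ subset of $\Sigma_v$.

In particular, a generic $C^\infty$ Morse function satisfies $\min_EL_{\lambda v}(E)=0$ for every rational $\lambda$. So "Gevrey" cannot be replaced by "$C^\infty$" in Klein's theorem. By [WZ], Theorem 1 is false for $d=1$ and $r\ge2$.

Put $\|f\|_h=\sum_k|\hat f(k)|e^{h|k|}$. Call a real Banach space $X$, continuously embedded in $C^1(\mathbb T^d)$, *admissible* if trigonometric polynomials are dense in it and $\|\cdot\|_X\le C\|\cdot\|_h$ for some $h>0$. Examples are $C^r$ with $r<\infty$, and the analytic and Gevrey spaces with norms $\sum|\hat f(k)|e^{h|k|^{1/s}}$, $s\ge1$.

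**Theorem 2.** Let $X$ be admissible. For generic $v\in X$, neither $L_v$ nor the IDS is Hölder continuous, with any exponent, on any open interval containing an energy $E\in\Sigma_v$ with $L_v(E)>0$.

Thus, in the settings of [BG, BGS, K], for generic analytic or Gevrey $v$ and all large rational $\lambda$, the function $L_{\lambda v}$ is Hölder on no open interval meeting the spectrum.

Both proofs start from potentials that behave in the opposite way. Let $(e_k)_{k\in\mathbb Z^d}$ be the real orthonormal Fourier basis, and let $\xi_k$ be independent standard Gaussians. For arbitrary $\kappa,h>0$, put
$$w=\kappa\sum_k e^{-2h|k|}\xi_ke_k .$$
Almost surely $\|w\|_h<\infty$.

**Theorem 3.** Let $v_0\in C^1(\mathbb T^d)$ be arbitrary and let $v=v_0+w$. Almost surely:

(a) For every $\lambda\ne0$, $L_{\lambda v}$ is continuous. It and the corresponding IDS are locally Hölder on $\{L_{\lambda v}>0\}$.

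(b) $L_{\lambda v}(E)\ge\log|\lambda|-C(v)$ for all $\lambda\neq0$ and all $E$.

(c) For almost every $x$, $H_v(x)$ has pure point spectrum in $\{L_v>0\}$, with exponentially decaying eigenfunctions.

By scaling and Fubini's theorem, (c) also holds for $\lambda v$ for almost every $\lambda$. No transversality is assumed, and no frequency is excluded. The question of positivity for the skew-shift with a small cosine potential is not addressed here.

### Method

Since $d\ge2$, a typical operator has a continuum of phases carrying a localized eigenfunction of a given typical energy. We show that the phase gradients of these eigenvalues average to zero. We then place finitely many such eigenfunctions along one orbit and tune their interaction. This produces a resonance that is flat to any prescribed order, which destroys Hölder continuity. In $C^r$, the resonance can be made exact on the base of a tower of definite measure, and this lowers the exponent by a definite amount.

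The idea of building high-order tangencies out of low-order ones comes from Gonchenko–Turaev–Shilnikov [GTS]. Lowering the exponent by an exact tangency follows [Bo, WY1]. Randomizing the sampling function to limit the number of resonances follows Chan and Chulaevsky [Ch, Chu]. Bounding the exponent through the density of states is as in [ShS], and Lemma 2.2 is in the spirit of [CGS].

## 2. Preliminaries

We write $H_I(x)$ for the restriction of $H_v(x)$ to an interval $I\subset\mathbb Z$. We use the following standard facts [DF].

- The Thouless formula holds: $L_v(E)=\int\log|E-y|\,d\nu_v(y)\ge0$.
- The measure $\nu_v$ is the phase average of the spectral measure of $\delta_0$, and the limit of the normalized eigenvalue counting measures. It has no atoms, and its support is $\Sigma_v$.
- Under uniform convergence of $v$, the measure $\nu_v$ varies weakly continuously, $\Sigma_v$ varies continuously, and $L_v(E)$ is upper semicontinuous.
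- Eigenvalues are simple, and spectrally almost every energy has a nonzero polynomially bounded solution.

### Dynamics and interpolation

The map $T^n$ is affine and commutes with translations in $x_1$. For some $\sigma\in(0,1)$ and all $n\neq0$, $N\ge1$,
$$\|DT^n\|\le C|n|,\qquad \operatorname{dist}(T^nx,x)\ge c|n|^{-\tau},\qquad \Big|\frac1N\sum_{j=1}^Nf(T^jx)-\int f\Big|\le CN^{-\sigma}\operatorname{Lip}f. \tag{2.1}$$
For the last bound, the averages of $e^{2\pi ik\cdot T^jx}$ are $O(|k|^CN^{-c})$ for $k\neq 0$. This follows by summing a geometric series, after one van der Corput differencing in the skew-shift case. Then approximate $f$ by its Fejér means.

Applying (2.1) to bump functions shows that an orbit segment of length $N$ is $CN^{-\sigma/(d+1)}$-dense, and that
$$\text{it has at most }CNs^d\text{ points in any ball of radius }s\ge N^{-\sigma/(d+1)}. \tag{2.2}$$

Fix $h$ and write $\|\cdot\|_*=\|\cdot\|_{2h}$. This norm is submultiplicative. Fix also exponents
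$$\beta=1-\frac{\sigma}{2d+2}<\gamma<\gamma'<1 .$$

**Lemma 2.1.** Let $S$ be a union of at most $J$ orbit segments, each of length at most $N$. Suppose that distinct points of $S$ are at least $\delta$ apart, where $\delta\le1$. Then any $R$-jets of size at most $1$ at the points of $S$ are realized by a real trigonometric polynomial $P$, linear in the data, with
$$\|P\|_*\le(e^{N^\beta}/\delta)^{C},\qquad C=C(J,R,h,T).$$

*Proof.* We may assume that $N$ is large. Put $q(x)=\sum_i\sin^2\pi x_i$ and $s=N^{-\sigma/(d+1)}$. A product of normalized Fejér kernels gives a trigonometric polynomial $K$ of degree $O(1/s)$ with $K(0)=1$, $0\le K\le1$, and $K\le\frac12$ outside $B(0,s)$.

First let $Z$ be a $cN^{-\tau}$-separated set that lies, apart from one point, in a single segment. For $z\in Z$ put
$$Q_z(x)=K(x-z)^m\prod_{z'\in Z\cap B(z,s),\ z'\ne z}\frac{q(x-z')}{q(z-z')}.$$
By (2.2), the product is bounded by $\exp(CNs^d\log N)$. Take $m$ to be a large multiple of $Ns^d\log N$. Then $Q_z(z)=1$, and $|Q_z|\le1/(2N+2)$ at the other points of $Z$. So the matrix $(Q_z(z'))$ has an inverse of norm at most $2$.

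The degree of $Q_z$ is $O(Ns^{d-1}\log N)$, which is $O(N^\beta)$ because $d\ge2$. Hence the indicator of any point of $Z$ is interpolated on $Z$ with norm at most $e^{CN^\beta}$.

Now let $y\in S$, and let $S'$ be one of the segments with $y$ removed. If $S'$ is nonempty, let $y'\in S'$ be nearest to $y$. The set $Z=(S'\setminus\{y'\})\cup\{y\}$ is $cN^{-\tau}$-separated. Interpolate the indicator of $y$ on $Z$, and multiply by $q(x-y')/q(y-y')$. The result equals $1$ at $y$ and vanishes on $S'$.

Multiply these functions over all the segments and take the $(R+1)$-st power. The product vanishes to order $R$ on $S\setminus\{y\}$. Multiplying by a polynomial of degree $R$ in the functions $\sin2\pi(x_i-y_i)$ gives the prescribed jet at $y$. Finally, sum over $y$. Each step respects the stated bound. ∎

### Determinants

**Lemma 2.2.** Let $\|v\|_{C^1}\le\Lambda$ and $|I|=n$.

(i) For Lipschitz $f$, we have $\big|\frac1n\operatorname{tr}f(H_I(x))-\int f\,d\nu_v\big|\le C_\Lambda n^{-\sigma/2}\operatorname{Lip}f$.

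(ii) Let $0<a\le\sigma/4$ and $D\ge1$. If $H'$ is symmetric, $\|H'-H_I(x)\|\le n^{-2a}$ and $\|H'^{-1}\|\le n^D$, then
$$\tfrac1n\log|\det H'|\ge L_v(0)-D\log n\cdot\nu_v([-n^{-a},n^{-a}])-o(1).$$
The term $o(1)$, as $n\to\infty$, is uniform for given $\Lambda,a,D$.

*Proof.* (i) Normalize $f(0)=0$ and $\operatorname{Lip}f=1$. Then $|\operatorname{tr}f(A)-\operatorname{tr}f(B)|$ is at most the trace norm of $A-B$. The function $f_m(x)=\frac1m\operatorname{tr}f(H_{[1,m]}(x))$ therefore has Lipschitz constant $O(m)$.

Cut $[1,n]$ into blocks of length $m$, average over the $m$ possible offsets, and apply (2.1). This gives
$$f_n(x)=\int f_m+O(1/m+m/n+mn^{-\sigma}).$$
Letting $n\to\infty$ shows that $\int f_m=\int f\,d\nu_v+O(1/m)$. Now take $m=\lfloor n^{\sigma/2}\rfloor$.

(ii) Let $f(y)=\log|y|$ for $|y|\ge n^{-a}$, let $f(y)=-D\log n$ for $|y|\le n^{-a}/2$, and interpolate linearly. Then $\operatorname{Lip}f=O(n^a\log n)$, and $f(y)\le\log|y|$ on the spectrum of $H'$. Replacing $H'$ by $H_I(x)$ changes $\frac1n\operatorname{tr}f$ by $o(1)$. Apply (i) and the Thouless formula. ∎

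**Lemma 2.3.** Let $v_j\to v$ uniformly.

(i) If $0\in\Sigma_v$ and $E_j$ is a point of $\Sigma_{v_j}$ nearest to $0$, then $E_j\to0$ and $L_{v_j}(E_j)\le L_{v_j}(0)+o(1)$.

(ii) If $\eta_j\to0$ and $\nu_{v_j}([-\eta_j,\eta_j])\ge c/\log(1/\eta_j)$, then $\limsup L_{v_j}(0)\le L_v(0)-c$.

*Proof.* (i) On $\Sigma_{v_j}$ we have $\log|y-E_j|-\log|y|\le\min(1,|E_j/y|)$. The integral of this bound tends to $0$, because $\nu_v$ has no atom at $0$.

(ii) For fixed $\delta>0$ and large $j$,
$$L_{v_j}(0)\le\int\log\max(|y|,\delta)\,d\nu_{v_j}-\nu_{v_j}([-\eta_j,\eta_j])\log(\delta/\eta_j).$$
Let $j\to\infty$ and then $\delta\to0$. ∎

### The resonance function

Write $G_I=H_I^{-1}$ when the inverse exists, and define
$$F_n(x)=v(x)-G_{[1,n]}(1,1)-G_{[-n,-1]}(-1,-1).$$
The *associated vector* $\varphi$ is supported in $[-n,n]$. It has $\varphi_0=1$, $\varphi_j=-G_{[1,n]}(j,1)$ for $j>0$, and $\varphi_j=-G_{[-n,-1]}(j,-1)$ for $j<0$. Cramer's rule and the resolvent identity give
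$$H\varphi=F_n\delta_0\pm\frac{\delta_{n+1}}{\det H_{[1,n]}}\pm\frac{\delta_{-n-1}}{\det H_{[-n,-1]}},\qquad \nabla F_n=\sum_j\varphi_j^2\,\nabla(v\circ T^j), \tag{2.3}$$
and, for $N>n$,
$$G_{[1,N]}(1,1)-G_{[1,n]}(1,1)=\frac{G_{[1,N]}(n+1,n+1)}{(\det H_{[1,n]})^2}. \tag{2.4}$$
The same identity holds on the left. We estimate derivatives using $\partial G=-G(\partial H)G$ and $\partial\log|\det H|=\operatorname{tr}(G\,\partial H)$.

## 3. Proof of Theorem 3

The Cameron–Martin norm of the Gaussian field $w$ is at most $C\|\cdot\|_*$. For linearly independent trigonometric polynomials $W_1,\dots,W_J$, orthogonal projection in that norm gives
$$w=w'+\sum_i t_iW_i,\qquad t=(t_i)\text{ independent of }w',\text{ with density at most }C\prod_i\|W_i\|_* . \tag{3.1}$$
Indeed, the covariance of $t$ is the inverse of the Gram matrix.

Let $H^\varepsilon(x)$ be $H_v(x)$ with its off-diagonal entries replaced by $\varepsilon$. Thus $H_{\lambda v}=\lambda H^{1/\lambda}$. Call $I$ *$\eta$-resonant* at $(x,\varepsilon,E)$ if $H^\varepsilon_I(x)$ has an eigenvalue within $\eta$ of $E$. Put $J=d+3$.

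**Lemma 3.1.** There is a constant $A$ such that almost surely the following holds for every $\Lambda$ and all $M\ge N\ge N_0(v,\Lambda)$. For all $x$ and all $|\varepsilon|,|E|\le\Lambda$, the interval $[1,M]$ does not contain $J$ disjoint $\eta$-resonant intervals of length at most $N$, where
$$\eta=\eta(N,M)=e^{-N^\gamma}M^{-A}.$$

*Proof.* Fix $x,\varepsilon,E$ and disjoint intervals $I_1,\dots,I_J$. By Lemma 2.1, choose $W_i$ equal to $1$ on the orbit segment of $I_i$ and to $0$ on the other segments. In (3.1), the variable $t_i$ translates the spectrum of the $i$-th block and leaves the others unchanged. So all $J$ intervals are $2\eta$-resonant with probability at most $C\eta^J(e^{N^\beta}M)^C$.

It suffices to treat integers $\Lambda$ on the event $\|v\|_{C^1}\le\Lambda$. On this event we may restrict $(x,\varepsilon,E)$ to a net of $C_\Lambda(M/\eta)^{d+2}$ points, at the cost of replacing $\eta$ by $2\eta$. There are at most $M^{2J}$ choices of intervals. The total probability of failure is therefore at most $C_\Lambda\eta\,(e^{N^\beta}M)^{C'}$, with $C'$ independent of $A$.

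For $A=C'+2$ this is summable over $N$ and $M$. The Borel–Cantelli lemma applies. ∎

**Eigenvalue counts.** Deleting one site changes the number of eigenvalues in an energy interval by at most one. In an interval of length at most $N$, take the shortest initial subinterval that is $\eta(N,N)$-resonant, delete its last site, and continue to its right. At most $J-1$ sites are deleted, and no remaining block is resonant. Hence the interval has fewer than $J$ eigenvalues within $\eta(N,N)$ of $E$.

Cut a general interval into pieces of length $N\approx(t/2)^{1/\gamma}$. For $t\ge1$, uniformly in $x$, $E$ and bounded $\varepsilon$, we get
$$\#\big(\operatorname{spec}H_I^\varepsilon(x)\cap[E-e^{-t},E+e^{-t}]\big)\le C(1+|I|\,t^{-1/\gamma}). \tag{3.2}$$
The density of states $\nu^\varepsilon$ of $H^\varepsilon$ therefore satisfies
$$\nu^\varepsilon([E-e^{-t},E+e^{-t}])\le Ct^{-1/\gamma}. \tag{3.3}$$

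**Continuity and part (b).** The bound (3.3) is integrable at $t=\infty$. So the logarithmic singularity in
$$L_{\lambda v}(E)=\log|\lambda|+\int\log|E/\lambda-y|\,d\nu^{1/\lambda}(y)$$
is uniformly integrable. This proves continuity, and proves (b) for $|\lambda|\ge1$. For $|\lambda|<1$, part (b) is trivial.

From now on take $\lambda=1$ and write $L=L_v$. In the proof of (a), other values of $\lambda\neq0$ only change constants.

**Green's functions.** Apply Lemma 2.2(i) to $f(y)=\log\max(|y-E|,e^{-t_0})$, with $t_0$ large. This gives $\log|\det(H_I-E)|\le|I|L(E)+o(|I|)$, uniformly in $x$ and bounded $E$.

Suppose that $\operatorname{dist}(E,\operatorname{spec}H_I)\ge e^{-t}$, where $t\ge1$. Integrating (3.2) shows that $\operatorname{tr}f(H_I)$ exceeds $\log|\det(H_I-E)|$ by at most $Ct+C|I|t_0^{1-1/\gamma}$. Hence $\log|\det(H_I-E)|\ge|I|L(E)-Ct-o(|I|)$. By Cramer's rule,
$$|(H_I-E)^{-1}(i,j)|\le\exp\big(-L(E)|i-j|+Ct+o(|I|)\big). \tag{3.4}$$

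**Hölder continuity.** Let $E$ range over a compact subset of $\{L>0\}$. For large $M$, put $N=\lceil(\log M)^{1/\gamma}\rceil$ and $\eta=\eta(2N+1,M)$. Then $\eta\ge M^{-C}$ and $\log(1/\eta)=o(N)$.

Call $j\in[1,M]$ bad if $[j-N,j+N]$ is $\eta$-resonant or is not contained in $[1,M]$. By Lemma 3.1 there are $O(N)$ bad sites. Let $\phi$ be a normalized eigenvector of $H_{[1,M]}$ with eigenvalue within $\eta/2$ of $E$. At every other site, (3.4) gives
$$|\phi_j|\le o(1)\,(|\phi_{j-N-1}|+|\phi_{j+N+1}|).$$
So the bad sites carry at least half of the mass of $\phi$. By Bessel's inequality there are $O(N)$ such eigenvectors.

Cutting long intervals into blocks of length $M$ gives $\nu_v([E-\eta/2,E+\eta/2])\le CN/M$. Thus the IDS is locally Hölder on $\{L>0\}$. By the Thouless formula, so is $L$. This proves (a).

**Localization.** Call $x$ *regular* if the following hold for all large $N$.

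- **(R1)** For disjoint intervals $I,I'\subset[-N,N]$, the spectra of $H_I(x)$ and $H_{I'}(x)$ are at least $e^{-N^\gamma}$ apart.
- **(R2)** Every normalized eigenvector $\phi$ of $H_{[-N,N]}(x)$ satisfies $\big|\sum_n\phi_n^2\,\partial_1v(T^nx)\big|\ge e^{-N^\gamma}$.

**Lemma 3.2.** Almost surely, almost every $x$ is regular.

*Proof.* Fix $x$ and use (3.1) with one function $W$. For (R1), take $W=1$ on the segment of $I$ and $W=0$ on that of $I'$. For (R2), take $W=0$ and $\partial_1W=1$ on the whole segment. Adding $tW$ then leaves $\phi$ unchanged and adds $t$ to the sum.

In both cases the probability of failure at scale $N$ is at most $C\exp(CN^\beta-N^\gamma)$. Apply the Borel–Cantelli lemma and Fubini's theorem. ∎

Let $x$ be regular, let $L(E)>0$, and let $\psi\ne0$ be a polynomially bounded solution at energy $E$. Put $\eta_n=\frac13e^{-(4n)^\gamma}$. For all large $n$ the interval $[-n,n]$ is $\eta_n$-resonant, since otherwise (3.4) forces $\psi_0=\psi_1=0$.

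By (R1), the intervals $[n+1,4n]$ and $[-4n,-n-1]$ are then not $\eta_n$-resonant. So (3.4) gives $|\psi_j|\le e^{-(L(E)-o(1))n}$ for $2n\le|j|\le3n$. This proves (c). ∎

## 4. Balanced families of eigenfunctions

Call $v$ *typical* if $\|v\|_h<\infty$ and the conclusions of Lemmas 3.1 and 3.2 hold for $v$. Taking $v_0$ to be a trigonometric polynomial and $\kappa$ small shows that typical potentials are dense in any admissible space with parameter $h$. In this section $v$ is typical.

Let $L(E)>0$. A *seed* at energy $E$ is a regular phase $x$ for which $H(x)$ has a normalized eigenvector $\psi$ with eigenvalue $E$ and $\psi_0>0$. This eigenvector decays exponentially. The *slope* of the seed is the row vector
$$g(x,E)=\sum_n\psi_n^2\,\nabla(v\circ T^n)(x).$$
Its first component is $g^1=\sum_n\psi_n^2\,\partial_1v(T^nx)$.

**Lemma 4.1.** Let $x$ be a seed at energy $E$.

(i) For large $\ell$, the inverses of $H_{[1,\ell]}(x)-E$ and $H_{[-\ell,-1]}(x)-E$ have norm at most $e^{\ell^{\gamma'}}$.

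(ii) If $x'$ is a seed at $E$ on another orbit, then $\operatorname{dist}(T^nx,x')\ge c\,e^{-|n|^{\gamma'}}$ for all $n$.

(iii) $g^1(x,E)\ne0$.

*Proof.* Truncating $\psi$ shows that $H_{[-m,m]}(x)$ has an eigenvalue within $Ce^{-cm}$ of $E$.

(i) Suppose that $H_{[1,\ell]}\phi=E'\phi$, with $\|\phi\|=1$ and $|E'-E|\le e^{-\ell^{\gamma'}}$. Green's identity reads
$$(E'-E)\langle\phi,\psi\rangle=-\phi_1\psi_0-\phi_\ell\psi_{\ell+1}.$$
So $|\phi_1|\le Ce^{-\ell^{\gamma'}}$. For $m=\lfloor\ell^{(\gamma+\gamma')/2}\rfloor$, the eigenvalue equation gives $|\phi_m|\le C^m|\phi_1|\le e^{-m}$. Thus $H_{[m+1,\ell]}$ also has an eigenvalue within $Ce^{-cm}$ of $E$. This contradicts (R1). The left side is treated in the same way.

(ii) Let $\delta=\operatorname{dist}(T^nx,x')$ and $m=\lfloor|n|/3\rfloor$. Translating and truncating the eigenvector of $x'$ shows that $H_{[n-m,n+m]}(x)$ has an eigenvalue within $C|n|\delta+Ce^{-cm}$ of $E$. For large $|n|$, compare this interval with $[-m,m]$ using (R1). For the remaining $n$, use $\delta>0$.

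(iii) By (i) and interlacing, $H_{[-\ell,\ell]}$ has at most one eigenvalue at distance less than $e^{-\ell^{\gamma'}}$ from $E$. Hence $\psi$ is within $Ce^{-c\ell}$ of a normalized eigenvector of this matrix. By (R2), $|g^1|\ge e^{-\ell^\gamma}-Ce^{-c\ell}>0$ for large $\ell$. ∎

Call a finite ordered family of seeds at one energy *balanced* in the following cases.

- For a translation: a combination of their slopes with positive coefficients vanishes.
- For the skew-shift: there are three seeds, and the signs of $g^1$ are $+,-,+$.

By Lemma 4.1(iii), a balanced family has at least two members.

**Lemma 4.2.** For $\nu_v$-almost every $E$ with $L(E)>0$, there are infinitely many balanced families at $E$, with all their seeds on distinct orbits.

*Proof.* Let $\mu_x$ be the spectral measure of $\delta_0$ for $H(x)$. Consider the measure $\mu=dx\,\mu_x(dE)$ on $\mathbb T^d\times\{L>0\}$. By localization, it is carried by the pairs $(x,E)$ for which $x$ is a seed at $E$. Its $E$-marginal is the restriction of $\nu_v$. Let $\mu^E$ be the conditional law of $x$ given $E$.

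*The measure $\mu^E$ has no atoms for almost every $E$.* Let $Z_K$ be the set of $(x,E)$ admitting a normalized eigenvector with
$$|\psi_n|\le Ke^{-|n|/K},\qquad \psi_0\ge1/K,\qquad |g^1|\ge1/K .$$
These sets are compact and their union carries $\mu$. By simplicity of eigenvalues, $\psi$ is continuous on each of them.

Write $x=(x_1,x')$. For two points of $Z_K$ with the same $x'$,
$$(\tilde E-E)\langle\psi,\tilde\psi\rangle=\sum_n\psi_n\tilde\psi_n\big(v(T^n\tilde x)-v(T^nx)\big).$$
Hence $\tilde E-E=(g^1+o(1))(\tilde x_1-x_1)$, uniformly as the two points approach each other. Each slice of $Z_K$ with fixed $x'$ is therefore covered by finitely many graphs of Lipschitz maps $E\mapsto x_1$.

Such maps send null sets to null sets. So the law of $(x',E)$ under $\mu$ is absolutely continuous. For almost every $E$, the $x'$-marginal of $\mu^E$ is then absolutely continuous on $\mathbb T^{d-1}$. Since $d\ge2$, there are no atoms.

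*The slope has mean zero.* Let $i$ be any coordinate for a translation, and let $i=1$ for the skew-shift. For $f\in C_c(\{L>0\})$,
$$\int fg^i\,d\mu=\int\sum_Ef(E)\sum_n\psi_0^2\psi_n^2\,\partial_iv(T^nx)\,dx=\int\partial_iv(x)\,\langle\delta_0,f(H(x))\delta_0\rangle\,dx .$$
The second equality follows by substituting $x\mapsto T^{-n}x$ and using $\sum_n\psi_{-n}^2=1$.

The last expression vanishes for every continuous $f$. Indeed, for $f(E)=E^p$, invariance of Lebesgue measure under $T$ shows that it equals
$$\frac1{p+1}\int\partial_i\langle\delta_0,H(x)^{p+1}\delta_0\rangle\,dx=0 .$$
So $\int g^i\,d\mu^E=0$ for almost every $E$.

*Choice of families.* Orbits are countable, hence $\mu^E$-null. We may therefore discard all orbits already used.

For the skew-shift, $g^1$ is nonzero and has mean zero, so both signs occur with positive measure. Choose the seeds one at a time.

For a translation, the mean of a bounded random vector lies in the convex hull of its values on any set of full measure. This follows by induction on the dimension, using a supporting hyperplane. It gives a balanced family. Seeds on the same orbit have the same slope and can be merged. ∎

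## 5. Flat resonances of every order

Say that $u$ has an *$(R,\rho)$-flat resonance* if there is $n\le1/\rho$ such that, for the potential $u$, all $x\in B(0,\rho)$, and both $I=[1,n]$ and $I=[-n,-1]$,
$$\|G_I(x)\|\le\rho^{-1},\qquad|\det H_I(x)|\ge\rho^{-R},\qquad|\partial^\alpha F_n(x)|\le\rho^{R-|\alpha|}\quad(|\alpha|\le R). \tag{5.1}$$

**Proposition 5.1.** Let $v$ be typical, let $E$ be as in Lemma 4.2, and let $R\ge1$. There are $u_k$ and $\rho_k\to0$ such that $\|u_k-(v-E)\|_*\to0$ and $u_k$ has an $(R,\rho_k)$-flat resonance.

*Proof.* Replace $v$ by $v-E$, and put $L=L_v(0)>0$.

Powers of linear forms span the homogeneous polynomials of each degree. So we can choose a basis
$$(y_s\cdot x)^{j_s},\qquad s=1,\dots,S,\qquad 0=j_1\le\dots\le j_S=R,$$
of the polynomials of degree at most $R$. Take one balanced family for each $s$, with all seeds on distinct orbits. List the seeds, family after family, as $x_1,\dots,x_M$. Let $\psi^{(i)}$ and $g_i$ be their eigenvectors and slopes.

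We use constants $0=b_0<b_1<\dots<b_{M+1}$, with $b_{i+1}-b_i=1$ when $i$ and $i+1$ belong to the same family. The gap before each family is chosen in Step 4, and the last gap in Step 5. These choices do not depend on $k$. All estimates are for $k\to\infty$.

**Step 1. Placing the seeds on one orbit.**

Put $a=\sigma/(10(d+1))$. By the density of orbit segments, there are integers
$$n_i\in[b_ik,\ b_ik+\sqrt k]\quad\text{with}\quad\operatorname{dist}(T^{n_i}0,x_i)\le k^{-4a}\qquad(1\le i\le M).$$
Set $n_0=0$, $n_{M+1}=-n_{-1}=\lceil b_{M+1}k\rceil$ and $n=n_{M+1}-1$. For $-1\le i\le M$, let $I_i=[n_i+1,n_{i+1}-1]$.

Put $q_i=(\psi^{(i)}_0)^{-2}g_i\,DT^{n_i}$. In each family there are positive weights $p_i$, bounded above and below independently of $k$, such that
$$\sum_ip_iq_i=0. \tag{5.2}$$
For a translation this is the definition of balance. For the skew-shift, number the family $1,2,3$. Then $q_i=c_i(1,m_i)$, where $m_i=n_i+O(1)$ and the constants $c_i$ have signs $+,-,+$. Take
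$$(p_1c_1,\ p_2c_2,\ p_3c_3)=k^{-1}(m_3-m_2,\ m_1-m_3,\ m_2-m_1).$$

Fix $p\in(1,1/\gamma')$ and let $\ell=\lceil(\log k)^p\rceil$. Then $e^{\ell^{\gamma'}}=k^{o(1)}$, while $e^{-c\ell}$ decays faster than every power of $k$. Call the intervals $[n_i-\ell,n_i+\ell]$, $1\le i\le M$, *cores*.

For $|j|\le\ell$, the core point $T^{n_i+j}0$ is within $C\ell k^{-4a}$ of $T^jx_i$. By (2.1) and Lemma 4.1(ii), the core points are $k^{-o(1)}$-separated. Lemma 2.1 therefore gives a perturbation of norm $k^{-4a+o(1)}$ with the following effect: the value and gradient of the new potential at $T^{n_i+j}0$ equal those of $v$ at $T^jx_i$.

**Step 2. Making the blocks $I_i$ nonresonant.**

For each $j\in[-n,n]$ outside the cores, Lemma 2.1 gives a trigonometric polynomial of norm $k^{O(1)}$ that equals $1$ at $T^j0$ and vanishes at all core points. Let $W$ be the sum of the squares of these polynomials. Then $\|W\|_*\le k^{C_0}$ for some $C_0$. The $1$-jet of $W$ vanishes at the core points, and $W\ge1$ at the other points $T^j0$, $|j|\le n$.

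Add $tW$ to the potential, with $0\le t\le k^{-C_0-1}$. In each matrix $H_{I_i}(0)$, eliminate the half-cores at its ends. These do not depend on $t$, and by Lemma 4.1(i) their inverses have norm $k^{o(1)}$.

The resulting Schur complements have $O(k)$ eigenvalues in total. Each increases with $t$ at rate at least $1$. So for some $t$, none lies within $k^{-C_0-3}$ of zero. For this $t$, block inversion gives
$$\|G_{I_i}(0)\|\le k^{C_0+4}\qquad(-1\le i\le M). \tag{5.3}$$

**Step 3. Making the sites $n_i$ exactly resonant.**

Eliminate all the blocks $I_i$ from $H_{[-n,n]}(x)$. For $x$ near $0$, this leaves a Jacobi matrix on the sites $n_0,\dots,n_M$, with diagonal and off-diagonal entries
$$\theta_i(x)=u(T^{n_i}x)-G_{I_{i-1}}(n_i-1,n_i-1)-G_{I_i}(n_i+1,n_i+1),\qquad t_i(x)=\frac{\pm1}{\det H_{I_i}(x)} .$$
Here $u$ is the current potential. We claim that a further perturbation of norm $O(e^{-c\ell})$ achieves
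$$\theta_i(0)=0,\qquad\nabla\theta_i(0)=q_i\qquad(1\le i\le M). \tag{5.4}$$

Consider first the original potential $v$ at the seed $x_i$. By Lemma 4.1(i) and exponential decay, the vector associated with $F_\ell(x_i)$ is $\psi^{(i)}/\psi_0^{(i)}+O(e^{-c\ell})$. By (2.3),
$$F_\ell(x_i)=O(e^{-c\ell}),\qquad\nabla F_\ell(x_i)=(\psi^{(i)}_0)^{-2}g_i+O(e^{-c\ell}),$$
and the reciprocals of the two half-core determinants are $O(e^{-c\ell})$.

Let $\zeta=(\zeta_i)\in(\mathbb R^{1+d})^M$ satisfy $|\zeta|\le e^{-c\ell/2}$. By Lemma 2.1, there is a perturbation, linear in $\zeta$ and of norm $k^{O(1)}|\zeta|$, that adds $\zeta_i$ to the $1$-jet of $u\circ T^{n_i}$ at $0$ and preserves the $1$-jets at all other core points. It preserves (5.3) up to a factor $2$.

By (2.4), replacing the two blocks in $\theta_i$ by the adjacent half-cores changes its $1$-jet by at most $k^{O(1)}e^{-2c\ell}$. Therefore
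$$(\theta_i(0),\nabla\theta_i(0))=(0,q_i)+\zeta_i+\mathcal E_i(\zeta),\qquad|\mathcal E(\zeta)|\le k^{O(1)}e^{-c\ell},$$
with $\mathcal E$ continuous. Brouwer's theorem gives a solution of $\zeta=-\mathcal E(\zeta)$. This proves (5.4).

The total perturbation so far is $O(k^{-3a})$. Apply Lemma 2.2(ii) with the original potential $v$. Its middle term tends to zero by (3.3), so
$$e^{L|I_i|/2}\le|\det H_{I_i}(0)|\le(\|v\|_\infty+3)^{|I_i|}. \tag{5.5}$$
By (5.3), the derivatives of $\theta_i$ and $\log|t_i|$ at $0$, up to order $R$, are $k^{O(1)}$.

**Step 4. Cancelling the Taylor coefficients of $F_n$.**

We may now add to the $R$-jet of each $\theta_i$ at $0$ an arbitrary polynomial of degree at most $R$ with coefficients $O(e^{-ck})$. To do so, apply Lemma 2.1 to the whole segment $\{T^j0:|j|\le n\}$, and change the $R$-jet of the potential only at the points $T^{n_i}0$. The matrices $H_{I_i}(0)$ and the $R$-jets of the $t_i$ are unchanged. The perturbation has norm at most $\exp(-ck+O(k^\beta))$, which tends to $0$. It remains to choose the polynomials.

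Gaussian elimination in the Jacobi matrix gives $F_n=\Phi_M$, where
$$z_1=\theta_1,\quad z_i=\theta_i-\frac{t_{i-1}^2}{z_{i-1}},\qquad \Pi_i=\frac{t_0\cdots t_{i-1}}{z_1\cdots z_{i-1}},\qquad \Phi_i=\theta_0-\sum_{m=1}^i\frac{\Pi_m^2}{z_m},$$
provided that all $z_i(0)\neq0$. We treat the families from left to right. The $s$-th family will cancel the $s$-th coefficient of the Taylor polynomial.

Suppose that the earlier families have been treated. Let the $s$-th family have indices $i_-,\dots,i_+$, and let $\Gamma=b_{i_-}-b_{i_--1}$ be the gap before it. Call a quantity *tame* if it is at most $e^{Bk}$ for large $k$, with $B$ independent of $\Gamma$ and of all later gaps. Quantities of size $k^{O(1)}$ are tame. The induction hypothesis is that the $R$-jets of $z_i$ and $1/z_i$ are tame for $i<i_-$. The $R$-jet of $\Phi_{i_--1}$ is then tame too.

For $i_-\le i<i_+$, add a constant to $\theta_i$ so that
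$$z_i(0)=|t_i(0)|\sqrt{p_{i+1}/p_i}. \tag{5.6}$$
If $\Gamma$ is large, (5.5) shows that the term $t_{i_--1}^2/z_{i_--1}$, when present, has $R$-jet $O(e^{-k})$. By (5.4) and (5.5), the added constants are therefore $O(e^{-ck})$.

Differentiating the recursion and using (5.6) gives
$$\nabla z_{i_-}(0)=q_{i_-}+O(e^{-ck}),\qquad p_i\nabla z_i(0)=p_iq_i+p_{i-1}\nabla z_{i-1}(0)+O(e^{-ck})\quad(i_-<i\le i_+).$$
Summing and using (5.2), we find $\nabla z_{i_+}(0)=O(e^{-ck})$. So, by adding a permitted affine function to $\theta_{i_+}$, we can arrange
$$z_{i_+}(0)=\epsilon,\qquad\nabla z_{i_+}(0)=\xi=\pm e^{-k}y_s,$$
for any $0<|\epsilon|\le e^{-k}$ and either sign.

For all such choices, the $R$-jets of $z_i$ and $\Pi_i/\Pi_i(0)$ are tame for $i\le i_+$. So are those of $1/z_i$ for $i<i_+$. The numbers $\Pi_i(0)$, $i_-\le i\le i_+$, do not depend on $\epsilon$ or $\xi$, and by (5.5),
$$0<|\Pi_i(0)|\le\text{tame}\cdot e^{-L\Gamma k/3}. \tag{5.7}$$
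For large $\Gamma$, the terms $\Pi_i^2/z_i$ with $i_-\le i<i_+$ thus have $R$-jets $O(e^{-k})$.

Put $j=j_s$, and let $c_*$ be the coefficient of $(y_s\cdot x)^j$ in the Taylor polynomial of $\Phi_{i_--1}$. If $|c_*|<e^{-k}$, replace $c_*$ by $e^{-k}$. Choose $\epsilon$ and the sign of $\xi$ so that
$$\Pi_{i_+}(0)^2\,\frac{(-\xi\cdot x)^j}{\epsilon^{j+1}}=c_*(y_s\cdot x)^j. \tag{5.8}$$
The signs can be matched through $\epsilon$ if $j$ is even, and through $\xi$ if $j$ is odd. The modulus is determined by
$$|\epsilon|^{j+1}=\Pi_{i_+}(0)^2e^{-jk}/|c_*| .$$
By (5.7), taking $\Gamma$ large makes $|\epsilon|\le e^{-Bk}$ for any prescribed $B$.

Expand $1/z_{i_+}$ as a geometric series. For $m\le j$, the part of degree $m$ in the Taylor series of $\Pi_{i_+}^2/z_{i_+}$ is
$$\Pi_{i_+}(0)^2\Big(\frac{(-\xi\cdot x)^m}{\epsilon^{m+1}}+O\big(\text{tame}\cdot|\epsilon|^{-m}\big)\Big).$$
Also $\Pi_{i_+}(0)^2|\epsilon|^{-j}=|c_*|e^{jk}|\epsilon|$. So the whole $j$-jet equals $c_*(y_s\cdot x)^j+O(\text{tame}\cdot|\epsilon|)$. Fix $\Gamma$ so large that this error is $O(e^{-k})$ and the earlier requirements hold.

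The $s$-th coefficient of $\Phi_{i_+}$ is now $O(e^{-k})$. The earlier basis elements have degree at most $j$, so their coefficients have changed by $O(e^{-k})$. By (5.5) and (5.8), $|\epsilon|\ge e^{-B'k}$, where $B'$ depends on $\Gamma$ but not on later gaps. This is the induction hypothesis for the next family.

After the last family, the $R$-jet of $F_n=\Phi_M$ is $O(e^{-k})$. Subtract it from $\theta_0$. All derivatives of $F_n$ at $0$ of order at most $R$ then vanish. Let $u_k$ be the resulting potential.

**Step 5. Choosing the radius.**

Block inversion, (5.3) and the bounds on $1/z_i(0)$ give
$$\|G_{[1,n]}(0)\|,\ \|G_{[-n,-1]}(0)\|\le e^{Bk},$$
with $B\ge1$ independent of $b_{M+1}$. Put $\rho=e^{-(B+1)(R+3)k}$. Then $n\le1/\rho$ for large $k$.

On $B(0,\rho)$, these inverses have norm at most $2e^{Bk}$, and the determinants change by a factor $1+o(1)$. The derivatives of $F_n$ of order $R+1$ are at most $e^{(B+1)(R+2)k}$ there. Taylor's formula gives the third bound in (5.1).

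Finally, $[-n,-1]=I_{-1}$ and
$$\det H_{[1,n]}(0)=\prod_{i=0}^M\det H_{I_i}(0)\prod_{i=1}^Mz_i(0).$$
By (5.5), both determinants exceed $2\rho^{-R}$ in modulus if $b_{M+1}$ is large enough. ∎

## 6. Proof of Theorem 2

Suppose that $u$ has an $(R,\rho)$-flat resonance. For $x\in B(0,\rho)$, the associated vector satisfies $\varphi_0=1$, $\|\varphi\|\le3/\rho$ and $\|H\varphi\|\le3\rho^R$.

Let $P$ be the spectral projection of $H_u(x)$ onto $[-6\rho^R,6\rho^R]$. Then $\|(1-P)\varphi\|\le\frac12$, so $\|P\delta_0\|\,\|\varphi\|\ge\frac12$. Integrating $\|P\delta_0\|^2$ over the ball gives
$$\nu_u([-6\rho^R,6\rho^R])\ge c\rho^{d+2}. \tag{6.1}$$

For a compact interval $\mathcal I$ with rational endpoints and an integer $m\ge1$, let $\mathcal C_{\mathcal I,m}$ be the set of $v\in X$ such that
$$L_v\ge\tfrac1m\text{ on }\mathcal I,\qquad\nu_v(\mathcal I)\ge\tfrac1m,\qquad\nu_v(\mathcal I')\le m|\mathcal I'|^{1/m}\text{ for all intervals }\mathcal I'\subset\mathcal I .$$
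This set is closed.

Suppose that it has interior points. Take a typical $v$ in its interior, and an energy $E$ in the interior of $\mathcal I$ as in Lemma 4.2. Apply Proposition 5.1 with $R>m(d+2)$. For large $k$ we have $u_k+E\in\mathcal C_{\mathcal I,m}$, which contradicts (6.1). So a generic $v$ lies in none of these sets.

Now suppose that the IDS of $v$ is Hölder near some $E\in\Sigma_v$ with $L_v(E)>0$. Then $L_v$ is continuous near $E$, so $v$ lies in some $\mathcal C_{\mathcal I,m}$.

If instead $L_v$ is $\alpha$-Hölder near $E$, with $0<\alpha<1$, then so is the IDS. Indeed, by the Thouless formula, $L_v(E'+i\eta)$ is the Poisson integral of $L_v|_{\mathbb R}$. For $E'$ near $E$ this gives
$$\tfrac12\log2\cdot\nu_v([E'-\eta,E'+\eta])\le L_v(E'+i\eta)-L_v(E')\le C\eta^\alpha .$$
This proves Theorem 2. ∎

## 7. Proof of Theorem 1

**Proposition 7.1.** Let $1\le r<\infty$ and $L_0>0$. There are $R$ and $c_0>0$ with the following property. Suppose that

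- $\|u\|_{C^r}\le\Lambda$;
- $u$ has an $(R,\rho)$-flat resonance, with $\rho\le\rho_0(\Lambda,r,L_0)$;
- $L_u(E)\ge L_0$ for $|E|\le\rho$.

Then there are $\tilde u\in C^r$ and $0<\eta\le\rho$ such that
$$\|\tilde u-u\|_{C^r}\le\rho,\qquad\nu_{\tilde u}([-\eta,\eta])\ge\frac{c_0}{\log(1/\eta)} .$$

*Proof.* Put $B=B(0,\rho)$, $N=\lceil\rho^{-4(d+1)/\sigma}\rceil$ and $s=N^{-\tau-1}$. All exponents of $N$ below depend only on $r$ and $T$. In particular, they do not depend on $R$. Let $C_1=(\tau+1)(d+r)+1$.

**Step 1. An energy shift.**

Let $0\le E\le N^{-C_2}$, with $C_2\ge3$. From now on, compute $H_I$, $G_I$, $F_n$ and $F_N$ for the potential $u-E$. The first two bounds in (5.1) persist up to a factor $2$. Moreover,
$$\|F_n\|_{C^r(B)}\le C\rho^{R-r}+N^{C-C_2},$$
with the exponent $C$ independent of $C_2$. Fix $C_2$ so that the last term is at most $N^{-C_1-1}$, and put $D=C_2+2$.

For each $x$, the proportion of such $E$ for which
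$$\|G_{[1,N]}(x)\|,\ \|G_{[-N,-1]}(x)\|\le N^D \tag{7.1}$$
fails is at most $4/N$. By Fubini's theorem, we can fix $E$ so that (7.1) holds on a compact set $\mathcal G\subset B(0,\rho/4)$ with $|\mathcal G|\ge c\rho^d$.

On the $N^{-D-2}$-neighbourhood of $\mathcal G$, (7.1) holds up to a factor $2$. Choose a smooth cutoff $\zeta$ supported there, with $\zeta=1$ on $\mathcal G$ and $\|\zeta\|_{C^r}\le N^C$. By (2.4),
$$\|\zeta(F_N-F_n)\|_{C^r}\le N^C\rho^{2R}.$$
Fix $R$ so large that the function $\Psi=F_n+\zeta(F_N-F_n)$ satisfies
$$\|\Psi\|_{C^r(B)}\le2N^{-C_1-1}. \tag{7.2}$$
Note that $\Psi=F_N$ on $\mathcal G$.

If $D\log N\cdot\nu_{u-E}([-N^{-\sigma/4},N^{-\sigma/4}])\ge L_0/4$, we are done, with $\tilde u=u-E$ and $\eta=N^{-\sigma/4}$. Otherwise Lemma 2.2(ii) gives
$$|\det H_{[1,N]}(x)|,\ |\det H_{[-N,-1]}(x)|\ge e^{L_0N/2}\qquad(x\in\mathcal G). \tag{7.3}$$

**Step 2. A tower.**

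We construct a smooth function $\chi$ supported in $B$, with $\|\chi\|_{C^r}\le N^{C_1}$, such that the set
$$Y=\{x\in\mathcal G:\ \chi(x)=1,\ \ \chi(T^jx)=0\text{ for }0<|j|\le N\}$$
has measure at least $c/N$.

Let $\chi_0$ be a smooth bump that equals $1$ on the unit ball and is supported in the ball of radius $2$. Choose $y_1,\dots,y_M$ independently and uniformly in $B(0,\rho/2)$, and put
$$\chi(x)=\sum_i\chi_0\big((x-y_i)/s\big).$$

Fix $x\in\mathcal G$. By (2.2), the segment $\{T^jx:|j|\le N\}$ has at most $CN\rho^d$ points in $B$. So a given $y_i$ lies within $2s$ of this segment with probability at most $C_*Ns^d$. Take $M=\lfloor(2C_*Ns^d)^{-1}\rfloor$. The bound on $\|\chi\|_{C^r}$ then holds.

Consider the event that one $y_i$ is within $s$ of $x$ and all the others are more than $2s$ from the segment. Its probability is at least
$$\tfrac12M(2s/\rho)^d\ge c/(N\rho^d).$$
On this event $x\in Y$, because $\operatorname{dist}(T^jx,x)>3s$ for $0<|j|\le N$. Integrating over $\mathcal G$ gives $\mathbb E|Y|\ge c/N$. Fix a choice with $|Y|\ge c/N$.

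**Step 3. Exact resonance on $Y$.**

Put $\tilde u=u-E-\chi\Psi$. By (7.2), $\|\tilde u-u\|_{C^r}\le C/N\le\rho$.

Let $x\in Y$. Among the sites of $[-N,N]$, the term $\chi\Psi$ changes only site $0$, where it subtracts $F_N(x)$. So the function $F_N$ of $\tilde u$ vanishes at $x$. By (2.3) and (7.3), the associated vector satisfies
$$\|H_{\tilde u}(x)\varphi\|\le\eta\|\varphi\|,\qquad\eta=2e^{-L_0N/2}.$$

Almost every orbit visits $Y$ with frequency $|Y|$, and consecutive visits are more than $N$ apart. Keep every third visit. The corresponding translated vectors have disjoint supports, and so do their images under $H_{\tilde u}$. The last inequality therefore holds on their span. Counting eigenvalues in long intervals gives
$$\nu_{\tilde u}([-\eta,\eta])\ge|Y|/3\ge c_0/\log(1/\eta).\qquad∎$$

**Proof of Theorem 1.** Let $\mathcal K=\{v\in C^r:0\in\Sigma_v\}$. This set is closed. We first show that
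$$\inf_{v\in U\cap\mathcal K}L_v(0)=0\quad\text{for every open }U\subset C^r\text{ that meets }\mathcal K. \tag{7.4}$$

Let $r<\infty$, and suppose that the infimum is $m>0$. Take $R$ and $c_0$ from Proposition 7.1 with $L_0=m/2$. Choose $v\in U\cap\mathcal K$ with $L_v(0)<m+c_0$.

Let $v_j\to v$ in $C^r$, and let $E_j$ be as in Lemma 2.3(i). Then $v_j-E_j\in U\cap\mathcal K$ for large $j$. Hence
$$\liminf L_{v_j}(0)\ge m\quad\text{for every sequence }v_j\to v\text{ in }C^r. \tag{7.5}$$
In particular, $L_u(E)\ge m/2$ for all $u$ near $v$ and all small $E$.

Typical potentials are dense. Their densities of states charge any given neighbourhood of $0$ once they are close enough to $v$. So Lemma 4.2 and Proposition 5.1 give $u_j\to v$ in $C^r$ with $(R,\rho_j)$-flat resonances and $\rho_j\to0$.

Proposition 7.1 and Lemma 2.3(ii) now give $\tilde u_j\to v$ in $C^r$ with
$$\limsup L_{\tilde u_j}(0)\le L_v(0)-c_0<m .$$
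This contradicts (7.5) and proves (7.4) for finite $r$.

For $r=\infty$, let $v\in\mathcal K$ and fix any finite $r'$. Choose $u$ that is $C^{r'}$-close to $v$, with $0\in\Sigma_u$ and $L_u(0)$ small. Approximate $u$ in $C^{r'}$ by smooth functions, and subtract from each its spectral point nearest to $0$. By upper semicontinuity and Lemma 2.3(i), the exponent stays small. This proves (7.4) for $r=\infty$.

(a) We may take $E=0$. The sets $O_m=\{v:L_v(0)<1/m\}$ are open. By (7.4), $O_m\cap\mathcal K$ is dense in $\mathcal K$. Baire's theorem in $\mathcal K$ gives the first assertion. The sets $O_m\cup(C^r\setminus\mathcal K)$ are open and dense in $C^r$, which gives the second.

(b) For an open interval $\mathcal I$ with rational endpoints, let $V_{\mathcal I}$ be the open set of $v$ with $\Sigma_v\cap\mathcal I\ne\emptyset$. Let $V_{\mathcal I,m}$ be the set of $v$ with $L_v(E)<1/m$ for some $E\in\Sigma_v\cap\mathcal I$. It is open by Lemma 2.3(i) and upper semicontinuity, and it is dense in $V_{\mathcal I}$ by (7.4).

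Thus each set $V_{\mathcal I,m}\cup(C^r\setminus\overline{V_{\mathcal I}})$ is open and dense. If $v$ lies in all of them, then $\{E\in\Sigma_v:L_v(E)<1/m\}$ is open and dense in $\Sigma_v$ for every $m$. Baire's theorem in $\Sigma_v$ completes the proof. ∎
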